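\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\GG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\col}{col}

\title{The $k$-plane maximal conjecture over finite fields\\ and non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the $k$-plane maximal conjecture of Ellenberg, Oberlin and Tao over finite fields. More generally, we determine the $L^{n/k}\to L^n$ norm of the $k$-plane maximal operator, up to a dimensional constant, over every finite quotient of the ring of integers of a non-archimedean local field. We deduce the analogue of Christ's mixed-norm conjecture for the $k$-plane transform over all such fields, in the full range of exponents, and a conjecture of Dhar on sections of subsets of $\Z_p^n$. The starting point is the use of Lubin--Tate torsion points in Salvatore's proof of the Kakeya conjecture over $\F_q((t))$.
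\end{abstract}

\section{Introduction}

Let $K$ be a non-archimedean local field with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\F_q$, normalized by $|\varpi|=1/q$. Let $1\le k<n$ and $d=n-k$.

\subsection*{Finite fields and finite rings}

Put $R_r=\OO/\varpi^r\OO$. Examples are $\F_q$ (for $r=1$), $\Z/p^r\Z$ and $\F_q[t]/(t^r)$. Let $G_r$ be the set of rank $k$ direct summands of $R_r^n$. For $f:R_r^n\to\mathbb C$ and $V\in G_r$ define
\[
f^*(V)=\max_{b\in R_r^n}\sum_{x\in b+V}|f(x)|.
\]

\begin{theorem}\label{main}
There is a constant $C_n$, depending only on $n$, such that for all $K,k,r$ and $f$,
\[
\Big(\frac1{|G_r|}\sum_{V\in G_r}f^*(V)^n\Big)^{1/n}\le C_n\,r^{1-k/n}\Big(\sum_{x\in R_r^n}|f(x)|^{n/k}\Big)^{k/n}.
\]
For all $K,n,k,r$, the factor $C_nr^{1-k/n}$ cannot be replaced by anything smaller than $\frac14r^{1-k/n}$.
\end{theorem}

The case $r=1$ is Conjecture 4.13 of Ellenberg, Oberlin and Tao \cite{EOT}. To my knowledge, the best previous results are the following.

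\begin{itemize}
\item \emph{Finite fields.} The paper \cite{EOT} proves the case $k=1$, and a mixed-norm substitute for general $k$; see also \cite{Bu}. Ellenberg and Erman \cite{EE} proved one consequence of the conjecture: a set with $m$ points on some $k$-plane in \emph{every} direction has $\gtrsim m^{n/k}$ points. Dhar, Dvir and Lund \cite{DDL} sharpened this.

\item \emph{$p$-adic planes.} For $k\ge2$, Dhar \cite{D3} proved an $L^{n-1}\to L^{n-1}$ bound for the $2$-plane operator on $\Z_p^n$. This is also the $p$-adic bound recorded in the recent account \cite{Li}. Dhar conjectured an $L^{n/k}\to L^n$ bound with no loss. Theorem~\ref{main} reaches these exponents, shows that a loss is necessary, and determines its order.

\item \emph{Lines.} For $k=1$, following Arsovski \cite{A} and Salvatore \cite{S}, Dhar \cite{D2} obtained the factor $O_n(r)$ over $\Z/p^r\Z$. We obtain the sharp factor $r^{1-1/n}$. In particular, a Kakeya set in $R_r^n$ has $\gtrsim_n q^{rn}/r^{n-1}$ points. Over $\Z/p^r\Z$ the previous bound was $p^{rn}/r^n$, and ours matches a construction in \cite{D1} for infinitely many $r$.
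\end{itemize}

\subsection*{Local fields}

Give the Grassmannian of $k$-dimensional subspaces $V\subset K^n$ its $\mathrm{GL}_n(\OO)$-invariant probability measure $dV$. Normalize Haar measure on $V$ and on $K^n/V$ so that $V\cap\OO^n$ and the image of $\OO^n$ have measure $1$. Define
\[
Tf(V,b)=\int_Vf(b+x)\,dx,\qquad Mf(V)=\sup_b|Tf(V,b)|,
\]
and write $\|F\|_{u,v}$ for the norm of $F(V,b)$ in $L^u_V(L^v_b)$, where $b\in K^n/V$.

\begin{theorem}\label{christ}
Let $1\le p<n/k$, let $\frac np=k+\frac{n-k}v$, and let $1\le u\le(n-k)p'$. Then
\[
\|Tf\|_{u,v}\le C(K,n,p)\,\|f\|_{L^p(K^n)}.
\]
\end{theorem}

This is exactly the range conjectured over $\mathbb R$ by Christ \cite{Ch}, including the affine-invariant exponent $u=(n-k)p'$. The classical Euclidean results \cite{OS,Dr,Ch} cover $p\le\frac{n+1}{k+1}$, and the whole range when $k\ge n/2$. I know of no earlier proof of the full range for all $n$ and $k$ over any local field.

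\begin{theorem}\label{sets}
Let $k\ge2$ and $1\le u<n$. Every Borel set $E\subset K^n$ satisfies
\[
\|M\one_E\|_{L^u(dV)}\le C(K,n,u)\,|E|^{k/n}.
\]
\end{theorem}

In particular, if $E$ meets some $k$-plane of every direction in measure at least $\delta^k$, then $|E|\gtrsim\delta^n$. Dhar \cite{D3} conjectured this for $\Z_p$ and proved $|E|\gtrsim\delta^{2(n-1)}$ for $k=2$. As in his maximal estimate, our constant may depend on the field. We do not treat his companion conjecture over the profinite integers.

We make no claim over $\mathbb R$, and we do not use the recently announced proof of Euclidean local smoothing \cite{OAI}.

\subsection*{Method}

The key idea of Salvatore \cite{S}, extending Arsovski \cite{A}, is to identify $R_r$ with the torsion points of a Lubin--Tate module and then reduce modulo the maximal ideal. All translations disappear under this reduction. We apply it to a whole ideal, and not just to one auxiliary polynomial. This follows the viewpoint of Ellenberg and Erman \cite{EE}, who degenerate finite sets to schemes by dilation. Functions are encoded by multiplicities, as in \cite{EE,D2}.

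The main new step is Proposition~\ref{scheme}, which bounds the sections of the resulting scheme. It is an analogue of the Busemann--Straus--Grinberg inequality of convex geometry \cite{Gri}. We prove it by eliminating one variable at a time and cutting by random hyperplanes.

Sections 2 and 3 prove Theorem~\ref{main}, and there implicit constants depend only on $n$. Sections 4--6 remove the logarithm to prove Theorems \ref{christ} and \ref{sets}. There constants may also depend on $K$ and on the exponents.

\section{Sections of an infinitesimal scheme}

We use the following results of Lubin and Tate \cite{LT}. There is a commutative formal group law $\oplus$ over $\OO$, and a ring homomorphism $a\mapsto[a](X)\in X\OO[[X]]$ from $\OO$ to its endomorphisms, with $[\varpi](X)=\varpi X+X^q$. The roots of $[\varpi^r]$ have absolute value less than $1$. Under these operations they form an $\OO$-module isomorphic to $R_r$, and they generate a finite totally ramified extension of $K$. Note that $[\varpi^e](X)\equiv X^{q^e}\pmod\varpi$.

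In this section fix $s\ge1$, and put
\[
R=R_s,\qquad N=q^s,\qquad S_n=\F_q[x_1,\dots,x_n]/(x_1^N,\dots,x_n^N).
\]
Write $x=(y_1,\dots,y_k,z_1,\dots,z_d)$. For $a\in R^k$ the element
\[
\ell_a=[a_1](y_1)\oplus\dots\oplus[a_k](y_k)\in S_k
\]
is well defined, because $[\varpi^s](y_i)=y_i^N=0$. It has no constant term, so $\ell_a^N=0$. Hence a matrix $A\in R^{d\times k}$ with rows $A_i$ defines a surjection
\[
\rho_A:S_n\to S_k,\qquad y_j\mapsto y_j,\quad z_i\mapsto\ell_{A_i}.
\]
Write $\col(I)$ for the codimension over $\F_q$ of an ideal $I$. Expectations are uniform unless another measure is indicated.

\begin{proposition}\label{scheme}
For $n\ge k$ and every ideal $I\subset S_n$,
\[
\E_A\col(\rho_AI)^n\lesssim s^{n-k}\col(I)^k.
\]
\end{proposition}

We first bound the intersection number of $k+1$ random hyperplanes.

\begin{lemma}\label{inter}
Let $\nu$ be a probability measure on $R^k$, with density $w$ relative to the uniform probability measure. For independent $a_0,\dots,a_k$ with law $\nu$,
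\[
Q(\nu):=\E\dim S_k/(\ell_{a_1}-\ell_{a_0},\dots,\ell_{a_k}-\ell_{a_0})\lesssim s\,\big(\E\, w^{(k+1)/k}\big)^k.
\]
\end{lemma}

\begin{proof}
The elements $\ell_a-\ell_{a'}$ and $\ell_{a-a'}$ vanish in the same quotient rings, so they generate the same ideal. The ideal generated by a family of elements $\ell_c$ depends only on the submodule spanned by the vectors $c$. Each $g\in\mathrm{GL}_k(R)$ induces an automorphism of $S_k$ taking $\ell_c$ to $\ell_{cg}$.

By Smith normal form we may therefore suppose that the $a_i-a_0$ span $\bigoplus_i\varpi^{e_i}R$, with $0\le e_i\le s$. The ideal is then $(y_1^{q^{e_1}},\dots,y_k^{q^{e_k}})$. Its codimension $q^{\sum e_i}$ equals the number of $y\in R^k$ with $a_0\cdot y=\dots=a_k\cdot y$. Thus
\[
Q(\nu)=\sum_{y\in R^k}\sum_{z\in R}F(y,z)^{k+1},\qquad F(y,z)=\nu\{a:a\cdot y=z\}.
\]

Let $\psi$ be an additive character of $R$ that is nontrivial on $\varpi^{s-1}R$, and let $\hat\nu(\xi)=\int\psi(a\cdot\xi)\,d\nu(a)$. Then $NF(y,z)=\sum_{\tau\in R}\hat\nu(\tau y)\psi(-\tau z)$. Paley's inequality \cite[Ch.~XII, \S5]{Z} states that
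\[
\Big\|\sum_{j\ge1}c_j\phi_j\Big\|_p^p\le C_p\sum_{j\ge1}j^{p-2}|c_j|^p\qquad(2\le p<\infty)
\]
for every orthonormal system with $|\phi_j|\le1$. Order the elements $\tau$ by increasing $o(\tau)=|\tau R|$. The position of $\tau$ is then at most $o(\tau)$. The map $y\mapsto\tau y$ is $(N/o(\tau))^k$-to-one, so
\[
Q(\nu)\lesssim N^{-k}\sum_\tau o(\tau)^{k-1}\sum_y|\hat\nu(\tau y)|^{k+1}\le\sum_\tau\frac1{o(\tau)}\sum_{\xi\in R^k}|\hat\nu(\xi)|^{k+1}.
\]
Now use $\sum_\tau1/o(\tau)\le s+1$ and the Hausdorff--Young inequality.
\end{proof}

Let $S$ be a finite commutative $\F_q$-algebra and $J\subset S[z]$ an ideal of finite codimension. Let $J_j\subset S$ be the ideal of coefficients of $z^j$ in elements of $J$ of degree at most $j$. These are the partial elimination ideals of Green \cite{Gre}. They increase with $j$. Filtering by degree shows that the polynomials of degree less than $t$ have an image of dimension $\sum_{j<t}\col(J_j)$ in $S[z]/J$. In particular,
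\begin{equation}\label{layers}
\col(J)=\sum_{j\ge0}\col(J_j).
\end{equation}

For the next two lemmas fix such an ideal $J\subset S_k[z]$, and put
\[
c_j=\col(J_j),\qquad\bar c_t=\frac{c_0+\dots+c_{t-1}}t,\qquad h_a=z-\ell_a,\qquad m(a)=\col\big(J+(h_a)\big).
\]
The first lemma is a random sampling argument in the spirit of Clarkson and Shor \cite{CS}.

\begin{lemma}\label{sample}
For every probability measure $\nu$ on $R^k$ and every integer $t\ge1$,
\[
\int m\,d\nu\le k\bar c_t+t^kQ(\nu).
\]
\end{lemma}

\begin{proof}
For a finite-dimensional $S_k[z]$-module $W$ put $\beta(W)=\int\dim(W/h_aW)\,d\nu(a)$. By right exactness, for submodules $W'\subset W$ we have
\[
\beta(W/W')\le\beta(W)\le\beta(W')+\beta(W/W').
\]

Let $W$ be any quotient of $S_k[z]/J$. Choose $a_1,\dots,a_t$ independently with law $\nu$, and put $W_0=W$, $W_i=h_{a_1}\cdots h_{a_i}W$ and $P=h_{a_1}\cdots h_{a_t}$. Since $a_{i+1}$ is independent of $W_i$, and $P$ is monic of degree $t$,
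\[
\sum_{i=0}^{t-1}\E\beta(W_i)=\sum_{i=0}^{t-1}\E\dim(W_i/W_{i+1})=\E\dim(W/PW)\le t\bar c_t.
\]
Also $\beta(W)\le\beta(W_i)+\beta(W/W_i)\le\beta(W_i)+\beta(W/PW)$. Averaging over $i$ and over the sample gives
\[
\beta(W)\le\bar c_t+\E\beta(W/PW).
\]
Apply this $k$ times, starting from $S_k[z]/J$, with independent products $P_1,\dots,P_k$. With a further independent $a_0$ of law $\nu$, we obtain
\[
\int m\,d\nu\le k\bar c_t+\E\dim S_k/\big(P_1(\ell_{a_0}),\dots,P_k(\ell_{a_0})\big).
\]

In any finite commutative algebra $S$ one has $\dim S/(gh)\le\dim S/(g)+\dim S/(h)$, because $S/(h)$ maps onto $(g)/(gh)$. So the last dimension is at most a sum of $t^k$ terms, one for each choice of a factor from each $P_i$. Every term has expectation $Q(\nu)$.
\end{proof}

\begin{lemma}\label{step}
For every integer $n\ge k+1$,
\[
\E_a\,m(a)^n\lesssim s\Big(\sum_{j\ge0}c_j^{(n-1)/k}\Big)^k.
\]
\end{lemma}

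\begin{proof}
We may assume that $m$ is not identically zero.

First let $n=k+1$, and put $L=\sum c_j$. Take $\nu$ with density $m^k/\E m^k$. Then $\lambda:=\int m\,d\nu=\E m^{k+1}/\E m^k$, and $\lambda\le L$. Use Lemma~\ref{sample} with $t=\lceil2kL/\lambda\rceil\lesssim L/\lambda$. Since $\bar c_t\le L/t$, it gives $\lambda/2\le t^kQ(\nu)$. By Lemma~\ref{inter},
\[
\frac{(\E m^{k+1})^{k+1}}{(\E m^k)^{k+1}}=\lambda^{k+1}\lesssim L^kQ(\nu)\lesssim sL^k\frac{(\E m^{k+1})^k}{(\E m^k)^{k+1}}.
\]
This is the claim.

Now let $n\ge k+2$, so that $\gamma=(n-1)/k>1$. Since $J_0\subset J$, we have $m\le c_0$. The sequence $\bar c_t$ is nonincreasing and tends to $0$. For $0<\lambda\le c_0$ let $\tau(\lambda)\ge1$ be the number of $t\ge1$ with $2k\bar c_t>\lambda$. Let $\delta(\lambda)$ be the proportion of $a$ with $m(a)\ge\lambda$.

If $\delta(\lambda)>0$, take $\nu$ uniform on these $a$, so that $Q(\nu)\lesssim s/\delta(\lambda)$. Lemma~\ref{sample} with $t=\tau(\lambda)+1$ gives $\delta(\lambda)\lesssim s\tau(\lambda)^k/\lambda$. Therefore
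\[
\E m^n\lesssim s\int_0^{c_0}\Big(\sum_{t\ge1}\one_{\lambda<2k\bar c_t}\Big)^k\lambda^{n-2}\,d\lambda\lesssim s\Big(\sum_{t\ge1}\bar c_t^{\,\gamma}\Big)^k\lesssim s\Big(\sum_{j\ge0}c_j^\gamma\Big)^k.
\]
The second step is Minkowski's inequality in $L^k(\lambda^{n-2}d\lambda)$, and the third is Hardy's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{scheme}]
We induct on $n$. The case $n=k$ is trivial. For $n>k$, pull $I$ back to $S_{n-1}[z]$, where $z=x_n$, and let $I_j\subset S_{n-1}$ be its partial elimination ideals. Write $A=(A',a)$, where $a$ is the last row.

Let $J\subset S_k[z]$ be the image of $I$ under $\rho_{A'}$, applied to coefficients. Then $J_j\supset\rho_{A'}I_j$ and $\col(\rho_AI)=\col(J+(h_a))$. Lemma~\ref{step}, Minkowski's inequality and the induction hypothesis give
\begin{align*}
\E_A\col(\rho_AI)^n&\lesssim s\,\E_{A'}\Big(\sum_j\col(\rho_{A'}I_j)^{(n-1)/k}\Big)^k\\
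&\le s\Big(\sum_j\big(\E_{A'}\col(\rho_{A'}I_j)^{n-1}\big)^{1/k}\Big)^k\lesssim s^{n-k}\Big(\sum_j\col(I_j)\Big)^k.
\end{align*}
By \eqref{layers}, the last sum is $\col(I)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\iota$ be an $\OO$-module isomorphism from $R_r$ to the roots of $[\varpi^r]$. We apply it to vectors coordinatewise. Let $L$ be the field generated by these roots. Its ring of integers $\OO_L$ has residue field $\F_q$.

\medskip\noindent\emph{Encoding the function.}
We may assume that $f\ge0$ and $\max f=q^{rk}$. Put $g=\lceil f^{1/k}\rceil\le q^r$. Since $\sum f^{n/k}\ge q^{rn}=|R_r^n|$, we have
\begin{equation}\label{round}
\sum g^n\lesssim\sum f^{n/k},\qquad\sum g^n\le q^{2rn}.
\end{equation}
For $\alpha\in R_r^n$ let $\mathfrak p_\alpha\subset\OO_L[[x_1,\dots,x_n]]$ be the kernel of evaluation at $\iota(\alpha)$. Put
\[
\mathcal I=\bigcap_\alpha\mathfrak p_\alpha^{g(\alpha)},
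\]
and let $I\subset\F_q[[x]]$ be the reduction of $\mathcal I$.

By Taylor expansion at $\iota(\alpha)$, the $\OO_L$-module $\OO_L[[x]]/\mathfrak p_\alpha^{g(\alpha)}$ is free of rank $\binom{g(\alpha)+n-1}n$. The module $\OO_L[[x]]/\mathcal I$ embeds in the direct sum of these modules. It has full rank there, by the Chinese remainder theorem in $L[x]$. As $\OO_L$ is a discrete valuation ring, it is free. Reducing it gives
\begin{equation}\label{flat}
\col(I)=\sum_\alpha\binom{g(\alpha)+n-1}n\le\sum_\alpha g(\alpha)^n.
\end{equation}
An ideal of codimension $c$ in $\F_q[[x]]$ contains the $c$-th power of the maximal ideal. So $I$ contains every $x_i^{q^s}$ for $s=2rn$, and we may regard it as an ideal of $S_n$.

\medskip\noindent\emph{Removing the translations.}
Let $A\in\OO^{d\times k}$ and $b\in R_r^d$. Consider the continuous $\OO_L$-algebra homomorphism $\phi:\OO_L[[y,z]]\to\OO_L[[y]]$ that fixes $y$ and sends
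\[
z_i\mapsto\iota(b_i)\oplus[A_{i1}](y_1)\oplus\dots\oplus[A_{ik}](y_k).
\]
Since $|\iota(b_i)|<1$, this map is well defined, and its reduction is the substitution $\rho_A$, whatever $b$ is.

For $\xi\in R_r^k$, the map $\phi$ sends $\mathfrak p_{(\xi,A\xi+b)}$ into the kernel $\mathfrak q_\xi$ of evaluation at $\iota(\xi)$. Hence $\rho_AI$ lies in the reduction of $\bigcap_\xi\mathfrak q_\xi^{g(\xi,A\xi+b)}$. The equality in \eqref{flat}, applied in $k$ variables, gives
\[
\col(\rho_AI)\ge\sum_\xi\binom{g(\xi,A\xi+b)+k-1}k\ge\frac1{k!}\sum_\xi f(\xi,A\xi+b).
\]

Let $V_A\in G_r$ be the graph of $A$ modulo $\varpi^r$. We have shown that $f^*(V_A)\le k!\col(\rho_AI)$. A uniform matrix modulo $\varpi^s$ is uniform modulo $\varpi^r$. So Proposition~\ref{scheme}, \eqref{round} and \eqref{flat} yield
\[
\E_Af^*(V_A)^n\lesssim r^{n-k}\Big(\sum f^{n/k}\Big)^k.
\]
Distinct matrices over $R_r$ have distinct graphs, and every member of $G_r$ is a graph after a permutation of the coordinates. Summing over permutations proves the upper bound.

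\medskip\noindent\emph{Sharpness.}
Take $f(x)=|R_rx|^{-k}$. For $1\le e\le r$, a free module of rank $j$ has $q^{ej}(1-q^{-j})$ elements with $|R_rx|=q^e$. Hence $f^*(V)\ge1+r(1-q^{-k})\ge r/2$ for every $V$, while $\sum f^{n/k}=1+r(1-q^{-n})\le2r$. \qed

\section{Preliminaries on the $k$-plane transform}

By rescaling, Theorem~\ref{main} implies the following. If $i,j\ge0$, and $f$ is supported in a ball of radius $q^i$ and constant on balls of radius $q^{-j}$, then
\begin{equation}\label{log}
\|Mf\|_n\lesssim(1+i+j)\|f\|_{n/k}.
\end{equation}
For $0\le\theta\le1$ put
\[
\frac1{p_\theta}=1-\theta+\frac{\theta k}n,\qquad u_\theta=\frac n\theta,\qquad v_\theta=\frac1{1-\theta},\qquad\|F\|_{[\theta]}=\|F\|_{u_\theta,v_\theta}.
\]
Since $dV$ is a probability measure, Theorem~\ref{christ} amounts to $\|Tf\|_{[\theta]}\lesssim\|f\|_{p_\theta}$ for $\theta<1$. The case $\theta=0$ is Fubini's theorem. We write $P=b+V$ for an affine plane and $dP=db\,dV$. At $\theta_*=n/(n+1)$ the norm $\|\cdot\|_{[\theta_*]}$ is that of $L^{n+1}(dP)$.

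We recall three standard identities, with their proofs over $K$.

\medskip\noindent\emph{Affine invariance.}
Let $g\in\mathrm{GL}_n(K)$, and let $\mathcal J$ be the Jacobian of $g:V\to gV$. The Jacobian of $g$ on $K^n/V$ is $|\det g|/\mathcal J$. The tangent space of the Grassmannian at $V$ is $\mathrm{Hom}(V,K^n/V)$, so the Jacobian there is $|\det g|^k\mathcal J^{-n}$. Also $T(f\circ g^{-1})(gP)=\mathcal J\,Tf(P)$. Since $u_\theta(1-1/v_\theta)=n$, the powers of $\mathcal J$ cancel:
\begin{equation}\label{aff}
\|T(f\circ g^{-1})\|_{[\theta]}=|\det g|^{1/p_\theta}\|Tf\|_{[\theta]}.
\end{equation}

\noindent\emph{The Blaschke--Petkantschin formula.}
Let $\Delta(x_0,\dots,x_k)$ be the $k$-dimensional measure of $x_0+\sum_i\OO(x_i-x_0)$. For $F\ge0$,
\begin{equation}\label{BP}
\int_{(K^n)^{k+1}}F=c\int\!\!\int_{P^{k+1}}F\,\Delta^d\,dx_0\cdots dx_k\,dP.
\end{equation}
Indeed, in the chart $P=\{(y,Ay+b)\}$ with $A\in\OO^{d\times k}$, the measure $dP$ is a constant multiple of $dA\,db$. The linear map $(A,b)\mapsto(Ay_i+b)_{i=0}^k$ has Jacobian $\Delta^d$.

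\medskip\noindent\emph{The $L^2$ identity.}
The Fourier transform of $Tf(V,\cdot)$ is the restriction of $\hat f$ to $V^\perp$. The average of the Haar measures of the spaces $V^\perp$ is $\mathrm{GL}_n(\OO)$-invariant and homogeneous of degree $n-k$. Thus
\begin{equation}\label{L2}
\|Tf\|_{L^2(dP)}^2=c\int|\hat f(\xi)|^2|\xi|^{-k}\,d\xi.
\end{equation}
Let $\mathsf A_j$ denote averaging over balls of radius $q^{-j}$. With the standard normalization, it is the Fourier projection to $|\xi|\le q^j$.

\medskip
A \emph{lattice} is a compact open $\OO$-submodule of a vector space over $K$, and an \emph{ellipsoid} is a translate of a lattice. For $B=x+\Lambda$ and an integer $D\ge0$, put $B^{(D)}=x+\varpi^{-D}\Lambda$. For ellipsoids in the same space,
\begin{equation}\label{engulf}
|B\cap B'|\ge q^{-D}|B'|\quad\Longrightarrow\quad B'\subset B^{(D)}.
\end{equation}
This holds because an $\OO$-module of order at most $q^D$ is killed by $\varpi^D$. There are only countably many ellipsoids in $K^j$, so the choices below can be made measurably, working in charts.

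\begin{lemma}\label{hull}
Let $Y\subset K^j$ have finite positive measure, let $0<\varepsilon<1$, and let $\sigma>0$. There is a lattice $\Lambda$ with
\[
|Y\setminus\Lambda|\le\varepsilon|Y|,\qquad|\Lambda|^\sigma\lesssim_j\varepsilon^{-j}\,\E|\det(y_1,\dots,y_j)|^\sigma,
\]
where the $y_i$ are independent and uniform in $Y$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the $\OO$-span of $h=\lceil4j/\varepsilon\rceil$ independent uniform points of $Y$. By Cramer's rule, the $\OO$-span of a finite spanning set is generated by any $j$ of its members that maximize $|\det|$. Hence $\E|\Lambda|^\sigma\le h^j\,\E|\det|^\sigma$. For the same reason, among $h+1$ such points at most $j$ lie outside the $\OO$-span of the others. By symmetry, $\E|Y\setminus\Lambda|\le j|Y|/(h+1)\le\varepsilon|Y|/4$. Apply Markov's inequality to both quantities.
\end{proof}

Let $E\subset K^n$ be compact and open, and put $m(P)=T\one_E(P)$. For each $P$ with $m(P)>0$, apply Lemma~\ref{hull} in $P$. As origin take a point $x_0\in E\cap P$ at which $\int_{(E\cap P)^k}\Delta^d$ is at most its mean. We get an ellipsoid $B_P\subset P$ containing at least half of $E\cap P$, with
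\[
m(P)^{k+1}|B_P|^d\lesssim\int_{(E\cap P)^{k+1}}\Delta^d.
\]
By \eqref{BP} and $|B_P|\ge m(P)/2$,
\begin{equation}\label{drury}
\int m^{n+1}\,dP\lesssim\int m^{k+1}|B_P|^d\,dP\lesssim|E|^{k+1}.
\end{equation}
The outer inequality is the restricted form of the Drury--Christ estimate.

\section{Proof of Theorem \ref{christ}}

We shall cover the relevant part of a set by a few ellipsoids, and apply \eqref{log} inside each of them. The first step is an inverse theorem for \eqref{drury}, in the spirit of Christ's work on quasiextremals \cite{Ch2}.

Put $[x,x']=x+\OO(x'-x)$. Call a set \emph{star-shaped about $x$} if it contains $[x,x']$ whenever it contains $x'$.

\begin{lemma}\label{LW}
If $Z_i\subset K^n$ is bounded, measurable and star-shaped about $x_i$ for $1\le i\le n$, then
\[
\int_{Z_1\cap\dots\cap Z_n}|\det(x_1-x,\dots,x_n-x)|^{1/(n-1)}\,dx\lesssim\prod_i|Z_i|^{1/(n-1)}.
\]
\end{lemma}

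\begin{proof}
If the $x_i$ are affinely dependent, the determinant vanishes. Otherwise, by affine invariance, assume that they are the standard basis vectors. The determinant is then $t$, where $1-t$ is the sum of the coordinates of $x$. Substitute $w=x/t$. Then $t=(1+\sum w_j)^{-1}$ and $dx=|t|^{n+1}dw$.

A line parallel to the $w_i$-axis corresponds to a line through $x_i$, on which $t$ is an affine parameter vanishing at $x_i$. On this line $Z_i$ is given by $|t|\le\sigma_i$, where $\sigma_i$ depends only on the other coordinates $w^{(i)}$. Integrating in $w_i$ gives $\int\sigma_i^n\,dw^{(i)}\lesssim|Z_i|$. The integral in the lemma is at most
\[
\int_{|t|\le\min\sigma_i}|t|^{n^2/(n-1)}\,dw\le\int\prod_i\sigma_i^{n/(n-1)}\,dw\le\prod_i\Big(\int\sigma_i^n\,dw^{(i)}\Big)^{1/(n-1)},
\]
by the Loomis--Whitney inequality.
\end{proof}

Fix a compact open set $E$ with $|E|\le1$, and let $m=T\one_E$ and $d\mu=m^{n+1}dP$. By \eqref{drury}, $\mu$ has total mass $O(1)$. Let $0<\eta\le1/2$. We write $a\lessapprox b$ if $a\le\eta^{-C}b$ for some $C=C(K,n)$.

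\begin{lemma}\label{inverse}
Let $\PP$ be a set of planes with $\mu(\PP)\ge\eta$. There is an ellipsoid $B\subset K^n$ with $|B|\lessapprox1$ and $\mu\{P\in\PP:B_P\subset B\}\gtrapprox1$.
\end{lemma}

\begin{proof}
By \eqref{drury}, $\int(|B_P|/m)^d\,d\mu\lesssim1$. After discarding at most half of $\PP$, we may assume that $m(P)>0$ and $|B_P|\lessapprox m(P)$ on $\PP$.

\emph{Step 1: neighbours.}
Let $\rho=\eta^{C_1}$, where $C_1$ will be chosen in Step 2. Let $\Gamma(x)$ be the set of $x'\ne x$ such that $E$ has density at least $\rho$ in $[x,x']$. This relation is symmetric. Let $Z(x)$ be the union of these segments, which is star-shaped about $x$.

On a line through $x$ that meets $\Gamma(x)$, the set $Z(x)$ is a ball about $x$, of some radius $a$, in which $E$ has density at least $\rho$. So the integral of $|x'-x|^{n-1}\one_E(x')$ along this line is $\gtrsim(\rho a)^n$. Polar coordinates give $|Z(x)|\lesssim\rho^{-n}$. Apply Lemma~\ref{LW} to $Z(x_1),\dots,Z(x_n)$ and integrate over $(x_1,\dots,x_n)\in E^n$. By symmetry of the relation,
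\begin{equation}\label{det}
\int_E\int_{(E\cap\Gamma(x))^n}|\det(x_1-x,\dots,x_n-x)|^{1/(n-1)}\,dx_1\cdots dx_n\,dx\lessapprox1.
\end{equation}

\emph{Step 2: good tuples.}
For $P\in\PP$, call $(x_0,\dots,x_k)\in(E\cap B_P)^{k+1}$ \emph{good} if $\Delta\ge\rho|B_P|$ and $x_1,\dots,x_k\in\Gamma(x_0)$.

The proportion of $B_P^{k+1}$ on which $\Delta<\rho|B_P|$ is at most $k\rho^{1/k}$. To see this, identify $B_P$ with $\OO^k$, and write $\Delta$ as the product of the distances from each point to the affine span of the preceding ones.

For fixed $x_0\in B_P$, the set $B_P\setminus\Gamma(x_0)$ is invariant under the measure-preserving maps $x\mapsto x_0+\zeta(x-x_0)$ with $\zeta\in\OO^\times$. Averaging over $\zeta$, and using $|\OO^\times|\ge1/2$, gives $|E\cap B_P\setminus\Gamma(x_0)|\le2\rho|B_P|$.

The set $E$ has density $\gtrapprox1$ in $B_P$, with an exponent independent of $C_1$. So for $C_1$ large, at least half of $(E\cap B_P)^{k+1}$ is good. By \eqref{BP}, the set $\GG\subset E^{k+1}$ of all good tuples has measure $\gamma\gtrapprox\mu(\PP)\gtrapprox1$.

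\emph{Step 3: one ellipsoid.}
Let $\GG_x\subset(E\cap\Gamma(x))^k$ be the section of $\GG$ at $x_0=x$. By Markov's inequality there is $\Omega\subset E$ with $|\Omega|\ge\gamma/4$, on which $|\GG_x|\ge\gamma/2$ and the inner integral in \eqref{det} is $\lessapprox1$.

For $x\in\Omega$ the set $(E\cap\Gamma(x))-x$ has measure $\gtrapprox1$. Apply Lemma~\ref{hull} to it with $\varepsilon=\gamma/(4k)$ and $\sigma=1/(n-1)$. We get an ellipsoid $B(x)\ni x$ with
\[
|B(x)|\lessapprox1,\qquad|E\cap B(x)|\gtrapprox1,\qquad|\GG_x\cap B(x)^k|\ge\gamma/4.
\]
By Cauchy--Schwarz, $\iint_{\Omega^2}|E\cap B(x)\cap B(x')|\,dx\,dx'\gtrapprox1$. So for some $x'$ we have $|B(x)\cap B(x')|\gtrapprox1$ for a set of $x\in\Omega$ of measure $\gtrapprox1$. By \eqref{engulf}, all these $B(x)$ lie in one ellipsoid $B_0$ with $|B_0|\lessapprox1$. Thus $|\GG\cap B_0^{k+1}|\gtrapprox1$.

Let $B=B_0^{(D)}$ with $D=\lceil\log_q(1/\rho)\rceil$. Suppose that a good tuple of $P$ lies in $B_0$. The ellipsoid $x_0+\sum\OO(x_i-x_0)$ then lies in $B_0\cap B_P$ and has measure at least $\rho|B_P|$. By \eqref{engulf} in $P$, we get $B_P\subset B$. Hence \eqref{BP} gives
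\[
1\lessapprox|\GG\cap B_0^{k+1}|\lesssim\int_{\{P\in\PP:\,B_P\subset B\}}|B_P|^{n+1}\,dP\lessapprox\mu\{P\in\PP:B_P\subset B\}.\qedhere
\]
\end{proof}

\begin{lemma}\label{split}
There is a function $\Phi(V)\ge0$ with
\[
\|\Phi\|_n\lesssim\log^2(1/\eta),\qquad\|(m-\Phi)_+\|_{L^{n+1}(dP)}\lesssim\eta^{1/(n+1)}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{inverse} repeatedly to the planes not yet covered. We obtain ellipsoids $B_1,\dots,B_J$, with $1\le J\lessapprox1$ and $|B_j|\lessapprox1$, and a set $\mathcal E$ of planes with $\mu(\mathcal E)\le\eta$, such that
\begin{equation}\label{cover}
m(P)\le2\max_jT\one_{E\cap B_j}(P)\qquad(P\notin\mathcal E).
\end{equation}
Put $\varepsilon=(\eta/J)^{n+1}$. Choose an integer $1\le D\lesssim\log(1/\eta)$ with $q^{-D}|B_j|\le\varepsilon/J$ for all $j$.

\emph{Clustering.}
We group the $B_j$ by the standard ball-growing procedure. Start with $W=E$. While some index $j$ is unassigned, do the following. If $|W\cap B_j|\le\varepsilon$, assign $j$ to the empty set. Otherwise, since $|W|\le1$, there is an integer $0\le t\le\log_2(1/\varepsilon)$ with
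\[
|W\cap B_j^{((t+1)D)}|\le2|W\cap B_j^{(tD)}|.
\]
Create a cluster $E_c=W\cap U_c$, where $U_c=B_j^{((t+1)D)}$. Assign to it every unassigned $i$ with $B_i\subset U_c$, including $j$. Then delete $B_j^{(tD)}$ from $W$.

There are at most $J$ clusters, and $\log|U_c|\le C\log^2(1/\eta)$. The deleted parts of $W$ are disjoint, so $\sum_c|E_c|\le2$. By \eqref{engulf}, an ellipsoid $B_i$ that remains unassigned loses at most $q^{-D}|B_i|\le\varepsilon/J$ in each deletion. Consequently, the part $F_i$ of $E\cap B_i$ that lies outside the set assigned to $i$ satisfies $|F_i|\le2\varepsilon$. All these sets are compact and open.

\emph{Smoothing.}
Identify $U_c$ affinely with $\OO^n$. In these coordinates put $g_c=\mathsf A_r\one_{E_c}$ and $h_c=\one_{E_c}-g_c$. There $|Th_c|\le1$, and $\int|Th_c|^2\lesssim q^{-r}$ by \eqref{L2}. Returning to the original coordinates by \eqref{aff},
\[
\int|Th_c|^{n+1}\,dP\lesssim|U_c|^{k+1}q^{-r}.
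\]
So we can choose $1\le r\lesssim\log^2(1/\eta)$ with $\|Th_c\|_{n+1}\le\varepsilon$ for all $c$. By \eqref{log} and \eqref{aff}, $\|Mg_c\|_n\lesssim r|E_c|^{k/n}$. Hence $\Phi=2\max_cMg_c$ (or $\Phi=0$ if there are no clusters) satisfies
\[
\|\Phi\|_n^n\lesssim r^n\sum_c|E_c|^k\lesssim r^n.
\]
By \eqref{cover},
\[
(m-\Phi)_+\le m\one_{\mathcal E}+2\sum_c|Th_c|+2\sum_iT\one_{F_i}.
\]
Using \eqref{drury} for the $F_i$, the $L^{n+1}$ norm of the right side is $\lesssim\eta^{1/(n+1)}+J\varepsilon+J\varepsilon^{(k+1)/(n+1)}\lesssim\eta^{1/(n+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{christ}]
Apply Lemma~\ref{split} with $\eta=2^{-(n+1)j}$ for $j\ge1$, and take successive maxima. We get $0=\Phi_0\le\Phi_1\le\cdots$ with $\|\Phi_j\|_n\lesssim j^3$ and $\|(m-\Phi_j)_+\|_{[\theta_*]}\lesssim2^{-j}$. For $j=0$ the latter bound is \eqref{drury}. Put
\[
m_j=(m-\Phi_{j-1})_+-(m-\Phi_j)_+.
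\]
Then $m=\sum_{j\ge1}m_j$ almost everywhere, $\|m_j\|_{[\theta_*]}\lesssim2^{-j}$, and $\|m_j\|_{[1]}\lesssim j^3$. By H\"older's inequality, $\sum_j\|m_j\|_{[\theta]}\lesssim1$ for $\theta_*\le\theta<1$. H\"older's inequality with the case $\theta=0$ bounds $\|m\|_{[\theta]}$ for $\theta<\theta_*$.

By \eqref{aff}, any nonempty compact open set can be rescaled to have measure in $(1/q,1]$. Therefore
\[
\|T\one_E\|_{[\theta]}\lesssim|E|^{1/p_\theta}\qquad(0\le\theta<1).
\]
This extends to open sets by monotone convergence, and to Borel sets by outer regularity. Decomposing a function into level sets shows that $T$ maps the Lorentz space $L^{p_\theta,1}$ to $L^{u_\theta}(L^{v_\theta})$.

The Lions--Peetre theorem \cite[\S1.18.4]{Tr} states that, for a Banach couple $(Y_0,Y_1)$,
\[
\big(L^{a_0}(Y_0),L^{a_1}(Y_1)\big)_{\vartheta,a}=L^a\big((Y_0,Y_1)_{\vartheta,a}\big)
\]
when $1\le a_0,a_1<\infty$, $0<\vartheta<1$ and $1/a=(1-\vartheta)/a_0+\vartheta/a_1$. The reciprocals of our exponents are affine in $\theta$. Interpolating between two parameters in $(0,1)$ on either side of $\theta$ therefore gives
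\[
T:L^{p_\theta,u_\theta}\to L^{u_\theta}(L^{v_\theta,u_\theta}).
\]
For $\theta_*\le\theta<1$ we have $p_\theta\le u_\theta\le v_\theta$, so this implies $\|Tf\|_{[\theta]}\lesssim\|f\|_{p_\theta}$. The range $0<\theta<\theta_*$ follows by the mixed-norm Riesz--Thorin theorem, applied between $0$ and $\theta_*$.
\end{proof}

\section{Proof of Theorem \ref{sets}}

Let $k\ge2$. As above, we may assume that $E$ is compact and open with $|E|\le1$, and we must show that $\|M\one_E\|_u\lesssim1$. For $i\ge0$ put
\[
M_if=\sup_BM(f\one_B),
\]
where $B$ ranges over the balls of radius $q^i$. These balls partition $K^n$. The functions $M_i\one_E$ increase to $M\one_E$. Let $\mathsf D_0=\mathsf A_0$ and $\mathsf D_j=\mathsf A_j-\mathsf A_{j-1}$ for $j\ge1$. These Fourier projections commute with multiplication by $\one_B$.

\begin{lemma}\label{light}
There is $c>0$ with the following property. Let $0<\gamma\le1$, and let $F\subset E$ be a compact open set meeting every unit ball in measure at most $\gamma$. Then for all $i,j\ge0$,
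\[
\|M_i\mathsf D_j\one_F\|_1\lesssim(1+i+j)\gamma^cq^{-cj}.
\]
\end{lemma}

\begin{proof}
We use the lifting argument of Bourgain and Oberlin \cite{Bo,Ob}, as Dhar does in \cite{D3}. Let $X$ be the $1$-plane transform, let $f=\mathsf D_j\one_F$, and let $v=(n-1)/(k-1)\in(1,n-1]$.

For a line $\ell\subset V$, the $k$-plane transform in direction $V$ is the $(k-1)$-plane transform of $X(\cdot)(\ell,\cdot)$ in direction $V/\ell$. Apply \eqref{log} in $K^n/\ell$, use $v\le n-1$, and average over $\ell$. This gives
\[
\|M_if\|_v^v\le\sum_B\|M(f\one_B)\|_v^v\lesssim(1+i+j)^v\,\Sigma_v,\qquad\text{where }\ \Sigma_w=\sum_B\|X(f\one_B)\|_w^w.
\]

The function $|f|$ is bounded by a sum of two averages of translates of $\one_E$. So $\Sigma_w\le\|X|f|\|_w^w\lesssim1$ for $w=1$ by Fubini's theorem, and for $w=n+1$ by \eqref{drury} for lines.

By \eqref{L2}, $\Sigma_2\lesssim q^{-j}$ for $j\ge1$. By \eqref{L2} and \eqref{BP}, for all $j\ge0$,
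\[
\Sigma_2\le\sum_B\|X\one_{F\cap B}\|_2^2\le\|X\one_F\|_2^2\lesssim\iint_{F\times F}|x-x'|^{1-n}\,dx\,dx'\lesssim\gamma^{1/n}.
\]
For the last bound, fix $x$ and split the integral in $x'$ at the distances $\gamma^{1/n}$, $1$ and $\gamma^{-1/n}$. The first two regions contribute $O(\gamma^{1/n})$, and the last two contribute $O(\gamma^{1-1/n})$.

Thus $\Sigma_2\lesssim\min(\gamma^{1/n},q^{-j})$. Since $1<v<n+1$, H\"older's inequality bounds $\Sigma_v$ by a constant times a positive power of $\Sigma_2$.
\end{proof}

Let $i\ge1$ and $\gamma=q^{-i/4}$. Call a unit ball \emph{heavy} if it meets $E$ in measure greater than $\gamma$. There are at most $1/\gamma$ heavy balls. Let $F$ be the part of $E$ outside them.

Call $V$ \emph{bad} if some translate of $V$ meets two heavy balls at distance $q^i$ from each other. For a given pair of balls, this forces a fixed unit vector to lie within $q^{-i}$ of $V$, which has probability $O(q^{-id})$. So the bad directions have measure $O(\gamma^{-2}q^{-i})$.

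Suppose that $V$ is not bad, $P$ is parallel to $V$, and $B$ has radius $q^i$. By the ultrametric inequality, the heavy balls meeting $P\cap B$ lie in a single ball of radius $q^{i-1}$. For any plane, each heavy ball contributes at most $1$ to the measure of its section. Hence
\[
0\le M_i\one_E-M_{i-1}\one_E\le M_i\one_F+\gamma^{-1}\one_{\mathrm{bad}}.
\]
Summing Lemma~\ref{light} over $j$, we obtain
\begin{equation}\label{incr}
\|M_i\one_E-M_{i-1}\one_E\|_1\lesssim(1+i)q^{-ci/4}+q^{-i/4}.
\end{equation}

We also have
\begin{equation}\label{Ln}
\|M_i\one_E\|_n\lesssim1+i\qquad(i\ge0).
\end{equation}
Indeed, \eqref{log} and $\sum_B|E\cap B|^k\le1$ give $\|M_i\mathsf A_j\one_E\|_n\lesssim1+i+j$. The function $M_i(\one_E-\mathsf A_j\one_E)$ is at most $q^{ik}$ pointwise. By Lemma~\ref{light} with $\gamma=1$, its $L^1$ norm is $O((1+i+j)q^{-cj})$. Taking $j$ to be a large multiple of $1+i$ proves \eqref{Ln}.

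By \eqref{incr}, \eqref{Ln} and H\"older's inequality, the norms $\|M_i\one_E-M_{i-1}\one_E\|_u$ decay geometrically in $i$ for every $u<n$. Summing them, and using \eqref{Ln} for $i=0$, gives $\|M\one_E\|_u\lesssim1$. \qed

\end{document}
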